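\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{The phase diagram of mixed $p$-spin glasses in a strong external field}
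\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the phase diagram of every mixed $p$-spin glass with Ising spins, at all temperatures, when the external field satisfies $h^2/\xi'(1)\ge 2\log\fp+\log\log\fp+K_0$. Here $\fp=2+\xi'''(1)/\xi''(1)$ is the effective degree of the mixture and $K_0$ is an absolute constant. In this region there is a single transition on cooling, and it occurs on the de Almeida--Thouless line. Beyond that line, the Parisi measure consists of two atoms joined by a smooth positive density. The threshold is optimal up to the value of $K_0$: for the pure $p$-spin model with $h^2/\xi'(1)\le 2\log p+\log\log p-K_0$, the de Almeida--Thouless line is not the phase boundary, and the support is disconnected whenever replica symmetry is broken. The same threshold governs the overlap gap at zero temperature.
\end{abstract}

\maketitle

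\section{Introduction}

Fix a nonzero series $\xi_0(q)=\sum_{p\ge2}\beta_p^2q^p$ with radius of convergence larger than one (the model), an inverse temperature $\beta>0$ and a field $h\ge0$, and put $\xi=\beta^2\xi_0$. Our subject is the Parisi functional
\begin{equation}\label{eq:P}
\cP(\mu)=u_\mu(0,h)-\frac12\int_0^1\xi''(q)\,\mu[0,q]\,q\,dq,\qquad \mu\in\Pr([0,1]),
\end{equation}
in which $u_\mu$ solves
\begin{equation}\label{eq:PDE}
\partial_qu_\mu+\frac{\xi''(q)}2\Big(\partial_{xx}u_\mu+\mu[0,q](\partial_xu_\mu)^2\Big)=0,\qquad u_\mu(1,x)=\log\cosh x .
\end{equation}
This functional has exactly one minimizer \cite{ACunique}, the \emph{Parisi measure}. Let $RS$, the replica symmetric phase, be the set of $(\beta,h)$ for which the minimizer is a single atom. With $Z$ a standard Gaussian, set
\[
F(q)=\E\tanh^2\big(h+\sqrt{\xi'(q)}Z\big),\qquad \alpha(q)=\xi''(q)\,\E\sech^4\big(h+\sqrt{\xi'(q)}Z\big),
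\]
\[
Q_*=\{q\in[0,1]:F(q)=q\},\qquad \alpha=\min_{q\in Q_*}\alpha(q),\qquad AT=\{(\beta,h):\alpha\le1\}.
\]
The set $\{\alpha=1\}$ is the generalized de Almeida--Thouless (AT) line.

Jagannath and Tobasco \cite{JT} proved that $RS\subset AT$. Their main theorem is a partial converse: given $\xi_0$ and $h_0>0$, there is a $\beta_u$ for which
\begin{equation}\label{eq:JT}
AT\cap\{\beta\ge\beta_u,\ h\ge h_0\}\subset RS .
\end{equation}
The equality $AT=RS$ is now known to hold for the Sherrington--Kirkpatrick (SK) model \cite{LopAT} and to fail for some other mixtures \cite{MS}. For a general model, \eqref{eq:JT} leaves two questions. How strong must the field be for the AT line to be the phase boundary? And which phase lies on the other side of the line? We answer the first question up to an additive absolute constant, uniformly over models of a given effective degree, and the second at all temperatures in the resulting range of fields.

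\subsection{Statement of main results}
Throughout, we write
\[
T=\xi'(1),\qquad S=\xi''(1),\qquad \eta=\frac h{\sqrt T},\qquad \fp=2+\frac{\xi'''(1)}{\xi''(1)},\qquad L(p)=2\log p+\log\log p .
\]
The normalized field $\eta$ is constant on each \emph{ray} $h/\beta=\text{const}$, and moving along a ray means cooling at a fixed physical field. The \emph{effective degree} $\fp\ge2$ depends only on $\xi_0$. It equals $p$ for the pure model $\xi_0(q)=\beta_p^2q^p$, and it is at most $p$ for a polynomial of degree $p$.

The letters $c$ and $K$ denote positive \emph{absolute} constants, which may change from line to line. In particular they do not depend on the model. We write $f\asymp g$ if $cg\le f\le Kg$. The constants $K_0$ and $c_0$ below are also absolute, and are fixed in the proofs.

\begin{theorem}\label{thm:strong}
For any model and any $(\beta,h)$ such that
\begin{equation}\label{eq:strong}
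\eta^2\ge L(\fp)+K_0,
\end{equation}
the following hold.
\begin{enumerate}
\item[(i)] The set $Q_*$ is a singleton, and $(\beta,h)\in RS$ if and only if $\alpha\le1$.
\item[(ii)] If $\alpha>1$, the Parisi measure is
\[
\mu=a_-\delta_{q_-}+f(q)\mathbf 1_{(q_-,q_+)}\,dq+a_+\delta_{q_+},
\]
where $q_-<q_+$, $a_\pm>0$, and $f$ is smooth and strictly positive on $[q_-,q_+]$. Moreover,
\[
1-q_-\asymp\frac ST\,e^{-\eta^2},\qquad 1-q_+\asymp\frac1S,\qquad \mu[0,q]\asymp\frac1{\sqrt{S(1-q)}}\quad\text{on }[q_-,q_+].
\]
\item[(iii)] Each ray in the region \eqref{eq:strong} meets the AT line exactly once, at an inverse temperature $\beta_c(\eta)$ that is smooth in $\eta$. The ray is in $RS$ exactly for $\beta\le\beta_c(\eta)$.
\end{enumerate}
\end{theorem}

Neither of the two terms of $L$ can be improved.

\begin{theorem}\label{thm:weak}
Consider the pure $p$-spin model with $p\ge3$, and suppose that
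\begin{equation}\label{eq:weak}
\eta^2\le L(p)-K_0 .
\end{equation}
Then, for every $\beta$, the smallest point in the support of the Parisi measure is isolated. In particular, the support is disconnected whenever $(\beta,h)\notin RS$. Furthermore, each ray in the region \eqref{eq:weak} with $\eta>0$ contains an open interval of points of $AT\setminus RS$.
\end{theorem}

Theorem \ref{thm:strong} rests on the next result, which restricts neither the temperature nor the field. Put
\[
\omega=\frac{c_0}{\fp\log\fp}.
\]

\begin{theorem}\label{thm:window}
For any model and any $(\beta,h)$, the Parisi measure $\mu$ has the following properties.
\begin{enumerate}
\item[(i)] If $q\in Q_*$, $q\ge1-\omega$ and $\alpha(q)\le1$, then $\mu=\delta_q$.
\item[(ii)] The set $\supp\mu\cap[1-\omega,1]$ is connected. If it is a nondegenerate interval $[q_-,q_+]$, then $1-q_+\asymp1/S$ and $\mu(\{q_+\})\ge c$. On $(q_-,q_+)$ the measure $\mu$ has a density $f$, which extends smoothly to $[q_-,q_+]$, and on this closed interval
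\begin{equation}\label{eq:density}
\mu[0,q]\asymp S^{-1/2}(1-q)^{-1/2},\qquad f(q)\ge c\,S^{-1/2}(1-q)^{-3/2}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) contains \eqref{eq:JT}. Indeed, if $h\ge h_0$, each $q\in Q_*$ is at least $\bar q=\frac12\tanh^2h_0$, and $\xi''(q)(1-q)^2\le\alpha(q)$ by Jensen's inequality. One may therefore take
\[
\beta_u=\frac{\fp\log\fp}{c_0\sqrt{\xi_0''(\bar q)}} .
\]
This allows $h_0=0$ when $\xi_0''(0)>0$. The width $\omega$ is optimal up to the value of $c_0$; see Remark \ref{rem:width}.
\end{remark}

Since the estimates are uniform in $\beta$, they persist at zero temperature. Each ray has a ground state Parisi formula, whose minimizer is a nondecreasing function $\gamma_*$ on $[0,1)$. We recall this formula, and Sellke's \emph{no overlap gap} property \cite{Sellke}, in Sect.\ \ref{sec:zero}.

\begin{corollary}\label{cor:zero}
For any model, under \eqref{eq:strong}, there is a $q_0<1$ such that $\gamma_*$ vanishes on $[0,q_0)$ and is strictly increasing on $[q_0,1)$. Hence the no overlap gap property holds. For the pure $p$-spin model with $p\ge3$, under \eqref{eq:weak}, this property fails.
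\end{corollary}

\begin{remark}
By \cite[Sect.\ 1]{Sellke}, it follows that under \eqref{eq:strong} an efficient message passing algorithm comes within $\eps N$ of the ground state energy of $N$ spins with high probability, for every mixture and every $\eps>0$. For the pure model with $p$ even, under \eqref{eq:weak}, such algorithms fail for small $\eps$.
\end{remark}

\begin{remark}
The proofs of the three theorems are effective, but we have not computed $K_0$ or $c_0$. Theorems \ref{thm:strong} and \ref{thm:weak} leave open the band $|\eta^2-L(p)|<K_0$. For an individual mixture, \eqref{eq:strong} need not be necessary, as the SK model shows.
\end{remark}

\subsection{Outline of proofs of main results and discussion}

\subsubsection{A common obstruction}
In the time $t=\xi'(q)$, the optimality conditions compare a moment $\Gamma(t)$ of the Auffinger--Chen diffusion with the inverse $\theta(t)$ of $\xi'$. A failure of the AT criterion and a gap in the support have the same consequence: the ratio $R=\Gamma'/\theta'$ has a local maximum of height at least one, inside an interval that carries no mass. It is enough to exclude such maxima.

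\subsubsection{Scale invariant estimates}
At time $t$ the solution of the Parisi PDE varies on a length $\ell=1/u_{xx}(t,0)$, which can be arbitrarily large at low temperature. On this scale the field enters through $\ell h/t$, and the mixture through $\ell^2\theta''/\theta'$. When these and $\ell^2/t$ are small, we prove that $\Gamma'''\ge c\,\ell^{-4}\Gamma'$ at critical points of $R$, so that these points are minima. We then show that at overlaps above $1-\omega$ the required smallness follows from $R\ge1$ itself, whatever $\beta$ and $h$ are. This gives Theorem \ref{thm:window}. Under \eqref{eq:strong}, either the whole support lies above $1-\omega$, or replica symmetry can be checked directly.

\subsubsection{The weak field argument}
If the lowest point of the support is not isolated, it is marginally stable. The law of the diffusion there is exactly Gaussian. We show that marginality keeps the exponential tilt of this Gaussian a fixed factor below the decay rate of $u_{xx}$. The self-consistency equations can then be evaluated up to constants, and they force $\eta^2\ge L(p)-K$.

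\subsubsection{Outline of paper}
Sect.\ \ref{sec:background} reviews earlier work and Sect.\ \ref{sec:opt} collects the optimality conditions. The scale invariant estimates occupy Sect.\ \ref{sec:scale}. Theorems \ref{thm:window}, \ref{thm:strong} and \ref{thm:weak} are proved in Sects.\ \ref{sec:window}, \ref{sec:strong} and \ref{sec:weak}, and Corollary \ref{cor:zero} in Sect.\ \ref{sec:zero}. Two maximum principle arguments are placed in the appendix, Sect.\ \ref{sec:app}.

\section{Background and relation to previous results}\label{sec:background}

The mixed $p$-spin Hamiltonian is the Gaussian process on $\{-1,1\}^N$ with mean $h\sum_i\sigma_i$ and covariance $N\xi(\sigma\cdot\sigma'/N)$. By the Parisi formula \cite{Tal,Pan}, its free energy per spin converges to $\log2+\min\cP$. The condition $\alpha\le1$ goes back to de Almeida and Thouless \cite{AT}, and Toninelli \cite{Ton} proved that it is necessary for replica symmetry in the SK model. The first order characterization of Parisi measures is due to Jagannath and Tobasco \cite{JT} and, independently, to W.-K.\ Chen \cite{Chen}.

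The SK model is now well understood. Lopatto proved that $AT=RS$ \cite{LopAT}, and that the support of the Parisi measure is an interval, first for $h=0$ \cite{LopFRSB} and then for $h>0$ \cite{LopField}. The last paper obtains, for SK in any positive field, the form of the measure in Theorem \ref{thm:strong}(ii). H.-B.\ Chen \cite{HBChen} treated SK at zero temperature and zero field.

Less is known for other models. Zhou \cite{Zhou} determined the phases of the pure $p$-spin model at $h=0$. Mourrat and Schertzer \cite{MS} constructed mixtures with $AT\ne RS$. For the pure model in a field, the replica analysis of de Oliveira and Fontanari \cite{OF} predicts that the transition changes from discontinuous to continuous as the field grows. We know of no earlier rigorous description of the whole symmetry breaking Parisi measure at $h>0$ for an Ising mixture other than SK, and of no earlier form of the threshold $L(p)$.

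Our method owes much to Lopatto's work. Excluding a gap through the sign of $\Gamma'''$ at a zero of $\Gamma''$ is the strategy of \cite{LopFRSB}. The shape inequalities of Lemma \ref{lem:backward}, and the zero field part of Lemma \ref{lem:forward}, also come from that line of work \cite{LopFRSB,HBChen}; the sign of $v_{xx}$ goes back to Ellis and Newman \cite{EN}. We reprove these for completeness. Our identity \eqref{eq:key} is a rearrangement of the covariance identity in \cite{LopFRSB}. Normalized profiles, the view of the field as a tilt, and the comparison with Brownian motion appear in \cite{LopField}. The bootstrap for smoothness of the density is from \cite{ACprop}.

These arguments give a strict sign when $\theta$ is linear, as it is for SK. For a general mixture one needs a lower bound that dominates the curvature of $\theta$, uniformly over all measures and temperatures. The new ingredients here are this bound (Proposition \ref{prop:main}), the estimate that verifies its hypotheses in a window of optimal width (Lemma \ref{lem:apriori}), and the converse (Proposition \ref{prop:marginal}).

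\section{Optimality conditions and a change of time}\label{sec:opt}

Let $\theta:[0,T]\to[0,1]$ be the inverse of $\xi'$. It is concave, and smooth on $(0,T]$. Given any $\mu\in\Pr([0,1])$, put $m(t)=\mu[0,\theta(t)]$ and $u(t,x)=u_\mu(\theta(t),x)$, so that $u_t+\frac12(u_{xx}+mu_x^2)=0$. With $W$ a Brownian motion, define
\[
B=u_x,\qquad C=u_{xx},\qquad \ell(t)=\frac1{C(t,0)},\qquad Y_t=h+W_t,\qquad X_t=Y_t+\int_0^tm(s)B(s,X_s)\,ds .
\]
The function $u$ is even in $x$, $|B|<1$, and $0<C\le1$. Its spatial derivatives of positive order are bounded and continuous, and they converge uniformly when the measures converge weakly; see \cite[Propositions 1 and 2]{ACprop} and \cite[Sect.\ 8]{JT}.

By a \emph{moment} we mean the expectation of a polynomial in $B,C,C_x,\dots$ evaluated at $(t,X_t)$. By Gronwall's inequality, moments are continuous in $\mu$. By It\^o's formula, every moment is Lipschitz in $t$, with right derivative $M_0+m(t)M_1$ for two other moments $M_0,M_1$. Define
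\begin{gather*}
\Gamma=\E B^2,\qquad \Gamma_1=\E C^2,\qquad \Gamma_2=\E[C_x^2-2mC^3],\\
\Gamma_3=\E[C_{xx}^2-12mCC_x^2+6m^2C^4],\qquad R(t)=\xi''(\theta(t))\,\Gamma_1(t).
\end{gather*}
The operator $\cL=\partial_t+\frac12\partial_{xx}+mB\partial_x$ satisfies $\cL B=0$, $\cL C=-mC^2$ and $\cL C_x=-3mCC_x$. Hence, in the sense of right derivatives,
\begin{equation}\label{eq:ito}
\Gamma'=\Gamma_1,\qquad \Gamma_1'=\Gamma_2,\qquad (\E C_x^2)'-2m\,(\E C^3)'=\Gamma_3 .
\end{equation}
In particular $\Gamma$ is increasing, $R=\Gamma'/\theta'$, and $\Gamma'''=\Gamma_3$ wherever $m$ is locally constant.

\begin{proposition}[{\cite[Proposition 1.1]{JT}}]\label{prop:opt}
A measure $\mu$ is the Parisi measure if and only if each $t\in\xi'(\supp\mu)$ minimizes $G(t)=\frac12\int_t^T(\Gamma-\theta)\,ds$ over $[0,T]$. In that case $\Gamma(t)=\theta(t)$ and $R(t)\le1$ for all such $t$.
\end{proposition}

Since $\Gamma(T)<1$, the point $1$ is never in the support of the Parisi measure.

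Now let $q\in Q_*$, $\mu=\delta_q$ and $a=\xi'(q)$. Then $X=Y$ on $[0,a]$, and $B(t,x)=\tanh x$ for $t\ge a$. Thus $\Gamma(a)=q$ and $R(a)=\alpha(q)$. Girsanov's theorem gives
\begin{equation}\label{eq:girsanov}
\Gamma_1(t)=e^{-(t-a)/2}\,\E\big[\sech(Y_a)\sech^3(Y_t)\big],\qquad t\ge a .
\end{equation}
The following criterion is as in \cite[Sect.\ 4]{JT}.

\begin{lemma}\label{lem:RS}
In this setting, if $\alpha(q)\le1$ and $\Gamma\le\theta$ on $[a,T]$, then $\delta_q$ is the Parisi measure. Both conditions hold if $R\le1$ on $[a,T]$.
\end{lemma}

\begin{proof}
On $[0,a)$ we have $m=0$, so $\Gamma_2\ge0$ and $R$ is nondecreasing. Therefore $R\le1$ and $\Gamma\ge\theta$ on $[0,a]$. It follows that $a$ minimizes $G$. For the last assertion, integrate $\Gamma'\le\theta'$.
\end{proof}

We record two more facts about fixed points. First,
\begin{equation}\label{eq:Fprime}
F'(q)=\xi''(q)\,\E\big[\sech^4Y_a-2\tanh^2Y_a\sech^2Y_a\big]\le\alpha(q).
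\end{equation}
Second, on a ray with $\eta>0$,
\begin{equation}\label{eq:ends}
\alpha<1\text{ and }(\beta,h)\in RS\text{ for small }\beta,\qquad \alpha\to\infty\text{ as }\beta\to\infty .
\end{equation}
For small $\beta$ this follows from $R\le S$. For large $\beta$, each $q\in Q_*$ is at least $\frac12\tanh^2h\ge\frac14$. The density of $Y_a$ on $[-1,1]$ is then of order $1/\beta$, while $\xi''(q)$ is of order $\beta^2$, with constants depending on the model and the ray.

\begin{lemma}\label{lem:compare}
For any $\mu$, we have $B(0,h)\ge\E\tanh Y_T$. If $g$ is even, nonincreasing on $[0,\infty)$ and bounded with all its derivatives, then $\E g(X_t)\le\E g(Y_t)$.
\end{lemma}

\begin{proof}
It\^o's formula gives $B(0,h)-\E\tanh Y_T=\int_0^Tm(s)\,\E(BC)(s,Y_s)\,ds$. The integrand is nonnegative, because $BC$ is odd and nonnegative on $[0,\infty)$, and $h\ge0$. Next, $\bar g(s,x)=\E g(x+W_{t-s})$ is even and nonincreasing in $|x|$. So $\E g(X_t)-\bar g(0,h)=\E\int_0^tm(s)(B\bar g_x)(s,X_s)\,ds\le0$.
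\end{proof}

\section{Scale invariant estimates}\label{sec:scale}

In this section $\mu$ is an arbitrary probability measure. The goal is the following estimate.

\begin{proposition}\label{prop:main}
There is an absolute constant $\eps\in(0,\frac1{10}]$ with the following property. Let $m$ be continuous at $t\in(0,T)$, and suppose that at this time
\begin{equation}\label{eq:small}
\ell^2<t,\qquad \ell h<\eps t,
\end{equation}
and $\ell^2|\Gamma_2|<\eps\Gamma_1$. Then
\begin{equation}\label{eq:main}
\Gamma_3\ge c\,\ell^{-4}\,\Gamma_1,\qquad 1-\Gamma\asymp\ell^2\,\Gamma_1,\qquad c\le m\ell\le1-c .
\end{equation}
\end{proposition}

\subsection{Profiles}
Let $m\ge0$ be a number, and let $B:\R\to\R$ be smooth and odd, with $C=B_x>0$ and $B(+\infty)=1$. Put
\[
z=-\frac{C_x}{2C},\qquad y=z_x,\qquad k=mC,\qquad j=y-k .
\]
We will often use the identities $k_x=-2zk$, $(C^{-1/2})_x=zC^{-1/2}$ and $(k+z^2)_x=2zj$.

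\begin{definition}
The pair $(B,m)$ is a \emph{profile} if
\begin{equation}\label{eq:profile}
j\ge0\quad\text{and}\quad -2zj\le j_x\le zj\qquad\text{on }[0,\infty).
\end{equation}
A profile is \emph{normalized} if $C(0)=1$.
\end{definition}

If $(B,m)$ is a profile and $\ell=1/C(0)$, then $(B(\ell\,\cdot),\ell m)$ is a normalized profile. The next lemma is proved in Sect.\ \ref{app:backward}.

\begin{lemma}\label{lem:backward}
For every $\mu$ and $t\in[0,T]$, the pair $(B(t,\cdot),m(t))$ is a profile.
\end{lemma}

\begin{lemma}\label{lem:profile}
For a normalized profile, with $y_0=y(0)$, the following hold on $[0,\infty)$.
\begin{enumerate}
\item[(a)] $C$ is nonincreasing and log-concave, $C\le e^{1-x/e}$, and $z\ge mB$.
\item[(b)] $m\le y_0$, \ $c\le y_0\le1$, \ $y_0C\le y\le y_0C^{-1/2}$, and $j(0)C\le j\le j(0)C^{-1/2}$.
\item[(c)] $y_0(1-C)\le z^2\le2C^{-1/2}$ and $y\le1+z^2/2$. On $[0,1]$, we have $C\ge c$ and $z\ge cx$.
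\item[(d)] $C^2/6\le1-B^2\le2C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $y\ge mC\ge0$ and $z(0)=0$, we have $z\ge mB\ge0$, and $C$ is nonincreasing and log-concave. From $\int_0^\infty C=1$ we get $C(e)\le1/e$, and log-concavity gives the decay in (a).

By \eqref{eq:profile}, $j/C$ is nondecreasing and $jC^{1/2}$ is nonincreasing. The same is then true with $y=j+mC$ in place of $j$. This gives the bounds on $y$ and $j$ in (b), and $m\le y_0$ is the inequality $j(0)\ge0$. Integrating $z_x=y$ and $(z^2)_x=2zy$, we obtain
\[
z\ge y_0B,\qquad y_0(1-C)\le z^2\le2y_0C^{-1/2}.
\]
Insert these in $1=\int_0^\infty2zC$. The first gives $1\ge y_0\int_0^\infty 2BC=y_0$. The last gives $1\le2\sqrt{2y_0}\int_0^\infty C^{3/4}\le K\sqrt{y_0}$. This completes (b).

Since $yC^{1/2}$ is nonincreasing,
\[
\frac{z^2}2=\int_0^x yC^{1/2}\,(C^{-1/2})_x\ge yC^{1/2}(C^{-1/2}-1)\ge y-1 .
\]
Also $|(C^{1/4})_x|=\frac12zC^{1/4}\le1/\sqrt2$. So $C\ge c$ on $[0,1]$, and $z\ge y_0B\ge cx$ there. This proves (c).

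Log-concavity gives $C(x+s)\le C(x)C(s)$ for $s\ge0$. Integrating in $s$ yields $1-B\le C$. Finally, $-(C^2)_x=4zC^2\le6C$, so $C^2\le6(1-B)$. These two bounds imply (d).
\end{proof}

\subsection{The law of the diffusion}
Let $\rho^h(t,\cdot)$ be the density of $X_t$, and let $\rho^0$ be the density of the same diffusion started at $0$. Put $v^h=mB-\partial_x\log\rho^h$ and $v=v^0$. The next lemma is proved in Sect.\ \ref{app:forward}.

\begin{lemma}\label{lem:forward}
Let $\mu$ have finite support and let $t>0$. Then $v$ is odd, and for $x\ge0$,
\[
0\le v\le\frac xt+m,\qquad v_x\ge\frac1t,\qquad v_{xx}\le0 .
\]
Moreover, $|v^h-v|\le h/t$ on $\R$.
\end{lemma}

The appendix also shows that, for finitely supported $\mu$, the functions $z$ and $v^h-(x-h)/t$ are bounded together with all their spatial derivatives. In particular the densities have Gaussian tails, which justifies the integrations by parts below.

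\subsection{Main estimate}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The hypotheses are strict inequalities and $m$ is continuous at $t$. By approximation, we may therefore assume that $\mu$ has finite support. Normalize the profile at time $t$, and replace $\rho^h(x)$ and $v^h(x)$ by $\ell\rho^h(\ell x)$ and $\ell v^h(\ell x)$, and likewise at zero field. For the rest of the proof, $B,C,m,z,\dots$ denote the normalized quantities. By \eqref{eq:small}, Lemma \ref{lem:forward} and $m\le1$, we have $0\le v\le x+1$ on $[0,\infty)$ and $|v^h-v|\le\eps$ on $\R$.

\emph{Step 1: removing the field.}
Let $w_h=C^2\rho^h/\rho^h(0)$ and $w=w_0$. Write $\av\cdot_h$ and $\av\cdot$ for the averages with respect to the probability densities proportional to $w_h$ and $w$. Since $(\log\rho^0)_x=mB-v$, and $mB\le z$ on $[0,\infty)$,
\[
C^2e^{-|x|-x^2/2}\le w\le C^{3/2},\qquad |\log(w_h/w)|\le\eps|x| .
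\]
Thus $w,w_h\ge c$ on $[-1,1]$. As $C^{1/2}\le Ke^{-|x|/(2e)}$ and $\eps\le\frac1{10}<\frac1{2e}$, it follows that
\begin{equation}\label{eq:perturb}
\av{|g|}+\av{|g|}_h\le K\quad\text{and}\quad|\av g_h-\av g|\le K\eps\qquad\text{whenever }|g|\le1/C .
\end{equation}
On $[0,1]$ both $z$ and $-C_x$ are at least $cx$. Hence
\begin{equation}\label{eq:nondeg}
\av{z^2}\ge c,\qquad \Var(C)\ge c,
\end{equation}
where variances and covariances refer to $\av\cdot$. None of these constants depends on $\eps$.

Define
\[
\phi=2z^2-k,\qquad I=16z^4-64z^2k+10k^2-16z^2j+8kj+4j^2 .
\]
From $C_x=-2zC$ and $C_{xx}=(4z^2-2y)C$ we find
\[
\frac{\ell^2\Gamma_2}{\Gamma_1}=2\av\phi_h,\qquad \frac{\ell^4\Gamma_3}{\Gamma_1}=\av I_h,\qquad \frac{1-\Gamma}{\ell^2\Gamma_1}=\Big\langle\frac{1-B^2}{C^2}\Big\rangle_h .
\]
Lemma \ref{lem:profile}(d) and \eqref{eq:perturb} now give the second claim in \eqref{eq:main}. The functions $|\phi|$ and $|I|$ are at most $K/C$. So $\bar\phi:=\av\phi$ satisfies $|\bar\phi|\le K\eps$, and $\av I_h\ge\av I-K\eps$.

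\emph{Step 2: bounds on $m$ and $j(0)$.}
Put $N=z-mB+v$. This function is odd, and $N_x=j+v_x\ge0$. We have $w_x=-(3z+N)w$. Hence the operator $Dg=g_x-(3z+N)g$ satisfies $(gw)_x=wDg$ and $\av{Dg}=0$. The choice $g=z$ gives
\begin{equation}\label{eq:meanj}
\av j=\av{z^2+zN}+\bar\phi\ge c-K\eps .
\end{equation}
On the other hand, $\av j\le j(0)\av{C^{-1/2}}\le Kj(0)$. For small $\eps$ we conclude that $j(0)\ge c$, and so $m=y_0-j(0)\le1-c$. Also $m\ge\av k=2\av{z^2}-\bar\phi\ge c$. This is the third claim in \eqref{eq:main}.

\emph{Step 3: an identity for $\av I$.}
Set
\[
A=zj-j_x,\qquad \Psi=N^2-N_x-z^2-k+5j .
\]
Using $\phi_x=6zk+4zj$, we compute
\begin{align*}
D(\phi N)&=-\phi(N^2-N_x)+(9zk+4zj-6z^3)N,\\
D(zk)&=k^2+kj-5z^2k-zkN,\\
D(zj)&=kj+j^2+zj_x-3z^2j-zjN,\\
D(z^3)&=3z^2k+3z^2j-3z^4-z^3N .
\end{align*}
These combine to give $I=\phi\Psi+4zA+D(\phi N+9zk+4zj-6z^3)$. From $\av{DN}=0$ and the identity in \eqref{eq:meanj}, we get $\av\Psi=4\bar\phi+2\av j$, so $|\av\Psi|\le K$. Furthermore,
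\[
\Psi_x=2NN_x-v_{xx}+2zj-4A .
\]
Let $\tau(x)=w(x)^{-1}\int_x^\infty(\phi-\bar\phi)w$. Then $\tau$ is odd, and $\Cov(\phi,g)=\av{\tau g_x}$ for $g=\Psi$ and $g=C$. We arrive at
\begin{equation}\label{eq:key}
\av I=\bar\phi\av\Psi+\av{\tau\,(2NN_x-v_{xx}+2zj)}+4\av{(z-\tau)A}.
\end{equation}

\emph{Step 4: positivity.}
We claim that $0\le\tau\le z$ on $[0,\infty)$. If an even function $g$ has mean zero and is nondecreasing on $[0,\infty)$, then $\int_x^\infty gw\ge0$ for $x\ge0$. With $g=\phi-\bar\phi$ this shows that $\tau\ge0$. Next, $(z-\tau)w=\int_x^\infty gw$ for
\[
g=-Dz-\phi+\bar\phi=z^2+zN-j+\bar\phi .
\]
This function is even, has mean zero, and satisfies $g_x\ge2zy-j_x\ge0$ on $[0,\infty)$. The claim follows.

On $[0,\infty)$ the odd functions $NN_x$, $-v_{xx}$ and $A$ are nonnegative, and $2zj\ge-j(0)C_x$. Thus \eqref{eq:key} gives
\[
\av I\ge j(0)\Cov(\phi,-C)-K\eps .
\]
Finally, $\phi_x\ge4zy\ge-2y_0C_x$ on $[0,\infty)$. So $\phi+2y_0C$ and $-C$ are both nondecreasing in $|x|$, and their covariance is nonnegative. That is, $\Cov(\phi,-C)\ge2y_0\Var(C)$. By \eqref{eq:nondeg}, Step 2 and $y_0\ge c$, we obtain $\av I_h\ge c-K\eps$. Taking $\eps$ small proves the first claim in \eqref{eq:main}.
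\end{proof}

\section{The high overlap argument}\label{sec:window}

We first check the hypotheses of Proposition \ref{prop:main} at overlaps above $1-\omega$. The measure $\mu$ is still arbitrary.

\begin{lemma}\label{lem:apriori}
If $c_0$ is small enough, the following holds. Suppose that $t\in(0,T)$ satisfies
\[
\theta(t)\ge1-\omega,\qquad \Gamma(t)\ge1-\omega,\qquad R(t)\ge1 .
\]
Then $\xi''(\theta(t))\ge S/2$, $t\ge T/2$, and \eqref{eq:small} holds. If in addition $m$ is continuous at $t$ and $\Gamma_2/\Gamma_1=\theta''/\theta'$ there, then \eqref{eq:main} holds, and
\begin{equation}\label{eq:curv}
\frac{\Gamma_3}{\Gamma_1}-\frac{\theta'''}{\theta'}\ge\frac c{\ell^4}.
\end{equation}
\end{lemma}

\begin{proof}
Take $c_0\le\frac13$, so that $\fp\omega\le\frac12$. The Cauchy--Schwarz inequality gives
\[
S^2\le T\sum_pp(p-1)^2\beta^2\beta_p^2=TS(\fp-1),
\]
so $S\le\fp T$. By convexity, $\xi''(\theta(t))\ge S-\omega\xi'''(1)\ge S/2$ and $t\ge T-\omega S\ge T/2$.

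The assumption $R\ge1$ implies $\Gamma_1\ge1/S$, and Lemma \ref{lem:profile}(d) implies $\ell^2\Gamma_1\le6(1-\Gamma)\le6\omega$. Therefore
\begin{equation}\label{eq:ell}
\ell^2\le6S\omega,\qquad s:=\frac t{\ell^2}\ge\frac{\log\fp}{12c_0}.
\end{equation}
In particular $s>1$ for small $c_0$.

By Lemmas \ref{lem:compare} and \ref{lem:profile}(a), separating the events $Y_t\ge h/2$ and $Y_t<h/2$,
\[
\frac1{2\fp}\le t\,\Gamma_1\le t\,\E C(t,Y_t)^2\le Ks\big(e^{-h/(e\ell)}+e^{-h^2/(8t)}\big).
\]
If $\ell h\ge\eps t$, then $h/\ell\ge\eps s$ and $h^2/t\ge\eps^2s$. As $\eps$ is now a fixed constant, the right side is at most $Ke^{-cs}\le K\fp^{-c/c_0}$. Since $\fp\ge2$, this is impossible for small $c_0$. Thus \eqref{eq:small} holds.

Let $\sigma=-\theta''/\theta'=\xi'''(\theta)/\xi''(\theta)^2$. Then $0\le\sigma\le4\fp/S$, so $\ell^2\sigma\le24\fp\omega\le35c_0$. For small $c_0$, Proposition \ref{prop:main} therefore applies under the additional hypotheses. Because $\xi''''\ge0$, we have $\theta'''/\theta'\le3\sigma^2\le Kc_0^2\ell^{-4}$. After a last decrease of $c_0$, this gives \eqref{eq:curv}.
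\end{proof}

\begin{lemma}\label{lem:nomax}
Suppose that $m$ is constant on $(a,b)$ and that $\Gamma(a)=\theta(a)\ge1-\omega$. Then $R$ has no local maximum in $(a,b)$ at which $R\ge1$.
\end{lemma}

\begin{proof}
At such a point, $0=(\log R)'=\Gamma_2/\Gamma_1-\theta''/\theta'$. Consequently $(\log R)''$ equals the left side of \eqref{eq:curv}, which is positive by Lemma \ref{lem:apriori}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:window}]
For (i), work with the measure $\delta_q$ and put $a=\xi'(q)$. Suppose that $\Gamma(s)>\theta(s)$ for some $s\in(a,T)$. Since $\Gamma(a)=\theta(a)$ and $\Gamma(T)<\theta(T)$, there are $a<t_1<s<t_2<T$ with $R(t_1)>1>R(t_2)$. As $R(a)\le1$, the maximum of $R$ on $[a,t_2]$ is interior and exceeds one. This contradicts Lemma \ref{lem:nomax}. So $\Gamma\le\theta$ on $[a,T]$, and Lemma \ref{lem:RS} applies.

For (ii), work with the Parisi measure. Suppose that $\theta(a)<\theta(b)$ are the endpoints of a gap in the support, with $\theta(a)\ge1-\omega$. By Proposition \ref{prop:opt},
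\[
R(a)\le1,\qquad R(b)\le1,\qquad \int_a^b(R-1)\,\theta'\,dt=0 .
\]
Either $R\equiv1$ on $[a,b]$, or $R$ has an interior maximum larger than one. Lemma \ref{lem:nomax} excludes both, which proves connectedness.

Now let $[a,b]=\xi'([q_-,q_+])$ be nondegenerate. On this interval $\Gamma=\theta$. By \eqref{eq:ito}, we have $R=1$ and $\Gamma_2=\theta''$ on $[a,b)$, that is,
\begin{equation}\label{eq:m}
m=\frac{\E C_x^2-\theta''}{2\,\E C^3}\qquad\text{on }[a,b).
\end{equation}
The right side is continuous on $[a,b]$. If it is $n$ times continuously differentiable, then all moments are $n+1$ times continuously differentiable on $[a,b]$, and so is the right side. Thus it is smooth on $[a,b]$.

All of Lemma \ref{lem:apriori} now applies at each point of $(a,b)$. With $q=\theta(t)$, the bounds \eqref{eq:main} give
\begin{equation}\label{eq:scaling}
\ell^2\asymp S(1-q),\qquad c\le m\ell\le1-c .
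\end{equation}
Differentiating \eqref{eq:m}, and using \eqref{eq:ito} and \eqref{eq:curv}, we get $2m'\,\E C^3=\Gamma_3-\theta'''\ge c\,\ell^{-4}\Gamma_1$. Since $\E C^3\le\Gamma_1/\ell$, the density satisfies $f(q)=\xi''(q)m'(t)\ge cS\ell^{-3}$. This proves \eqref{eq:density} in the interior.

These bounds extend to one-sided limits at the endpoints. As $q_+$ is the largest point of the support, $B(b,\cdot)=\tanh$ and $\ell(b)=1$. So \eqref{eq:scaling} gives $S(1-q_+)\asymp1$ and $\mu(\{q_+\})=1-m(b-)\ge c$. It follows that \eqref{eq:density} holds on the closed interval.
\end{proof}

\section{The strong field argument}\label{sec:strong}

Assume \eqref{eq:strong}, and put $\delta=\fp\,\eta\,e^{-\eta^2/2}$. The function $\eta e^{-\eta^2/2}$ decreases for $\eta\ge1$, and $\log\fp\le L(\fp)\le3\log\fp$. Hence
\begin{equation}\label{eq:delta}
\delta\le\sqrt{3+2K_0}\;e^{-K_0/2},\qquad \eta^2\ge\max(\log\fp,K_0).
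\end{equation}
We can therefore make $\delta$ and $1/\eta$ as small as we wish by choosing $K_0$ large. Let $\lambda=h/T$, so that $\lambda\sqrt T=\eta$. We treat $\lambda\le1$ and $\lambda\ge1$ separately.

\begin{lemma}\label{lem:low}
If $\lambda\le1$, then $Q_*$ and the support of the Parisi measure lie in $[1-\omega,1]$.
\end{lemma}

\begin{proof}
The density of $Y_T$ is at most $(2\pi T)^{-1/2}e^{-\eta^2/2}e^{\lambda x}$. For any measure and any $t$, we have $\Gamma(t)\ge B(0,h)^2$. By Lemma \ref{lem:compare},
\begin{equation}\label{eq:near1}
1-\Gamma(t)\le2\,\E(1-\tanh Y_T)\le\frac{4e^{-\eta^2/2}}{\sqrt{2\pi T}}\int\min(1,e^{-2x})e^{\lambda x}dx\le\frac{4e^{-\eta^2/2}}\eta .
\end{equation}
The right side equals $4\delta/(\fp\eta^2)$, which is at most $\omega$ by \eqref{eq:delta}. Apply this to the Parisi measure, and to $\delta_q$ for $q\in Q_*$.
\end{proof}

\begin{lemma}\label{lem:high}
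If $\lambda\ge1$ and $q\in Q_*$, then $\alpha(q)<1$ and $\delta_q$ is the Parisi measure.
\end{lemma}

\begin{proof}
Let $\mu=\delta_q$, $a=\xi'(q)$ and $t\in[a,T]$.

Suppose first that $\lambda\le7/2$. For $T/2\le s\le T$, the density of $Y_s$ is at most
\[
(2\pi s)^{-1/2}e^{\lambda(x-h)+\lambda^2s/2}\le T^{-1/2}e^{-\eta^2/2}e^{\lambda x}.
\]
For $s\le T/2$, the bound $\sech^4x\le16e^{-\lambda x}$ gives $\E\sech^4Y_s\le16e^{-\eta^2/2-T/4}$. In both ranges, $\E\sech^4Y_s\le KT^{-1/2}e^{-\eta^2/2}$. By \eqref{eq:girsanov} and H\"older's inequality, $\Gamma_1(t)$ obeys the same bound. Since $S\le\fp T$ and $\sqrt T\le\eta$, we get $R(t)\le K\delta<1$. Lemma \ref{lem:RS} now applies.

Suppose next that $\lambda\ge7/2$. From \eqref{eq:girsanov} and $\sech x\le2e^{-x}$, we have $\Gamma_1(t)\le16e^{-4h+8a+4(t-a)}$. As $h\ge2a$,
\[
1-q\ge\E\big[e^{-2Y_a};Y_a\ge0\big]=e^{-2h+2a}\,\mathbb P(Y_a\ge2a)\ge\tfrac12e^{-2h+2a}.
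\]
Therefore
\[
\frac{T\,\Gamma_1(t)}{1-q}\le32\,Te^{-2h+6T}\le\frac{32\,h^2e^{-2h/7}}{\eta^2}\le\frac K{\eta^2}<1 .
\]
Convexity of $\xi'$ gives $\xi''(q)(1-q)\le T$, so $\alpha(q)<1$. Concavity of $\theta$ gives
\[
\Gamma(t)\le q+(1-q)(t-a)/T\le\theta(t).
\]
Again Lemma \ref{lem:RS} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
(i) For $\lambda\ge1$, use Lemma \ref{lem:high} and the uniqueness of the Parisi measure. In this case $F'<1$ at the fixed point, by \eqref{eq:Fprime}.

Let $\lambda\le1$. The formula for the Gaussian density shows that $\sqrt s\,\E\sech^2Y_s$ is nondecreasing in $s$. So at any $q\in Q_*$, by Lemma \ref{lem:low},
\[
F'(q)\le\frac{\xi''(q)(1-q)}{2\xi'(q)}\le\frac{S\omega}T<1 .
\]
Thus $F(q)-q$ has negative derivative at each of its zeros, and it has only one. Theorem \ref{thm:window}(i) and the inclusion $RS\subset AT$ give the rest of (i).

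(ii) If $\alpha>1$, then $\lambda<1$ and the Parisi measure is not an atom. By Lemma \ref{lem:low}, Theorem \ref{thm:window}(ii) describes its entire support. In particular $a_-=\mu[0,q_-]>0$. Only the estimate of $q_-$ remains.

Let $a=\xi'(q_-)$ and $\ell=\ell(a)$. By continuity, \eqref{eq:small} and \eqref{eq:scaling} give $\ell^2\le a$, $\ell h\le\eps a$ and $T-a\le S(1-q_-)\le K\ell^2$. Hence $0\le h^2/a-\eta^2\le K(\ell h/a)^2\le K$. Since $X_a=Y_a$, Lemma \ref{lem:profile}(a),(c) yields
\[
\frac1S\asymp\Gamma_1(a)=\frac{e^{-h^2/(2a)}}{\sqrt{2\pi a}}\int C(a,x)^2e^{hx/a-x^2/(2a)}\,dx\asymp\frac{e^{-\eta^2/2}}{\ell\sqrt T}.
\]
Thus $1-q_-\asymp\ell^2/S\asymp(S/T)e^{-\eta^2}$.

(iii) Regard $\beta,\eta,q$ as independent variables. The unique fixed point $q_*$ satisfies $F'(q_*)<1$, and $F$ increases with $\beta$. So $q_*$ is smooth in $(\beta,\eta)$ and nondecreasing in $\beta$.

Suppose that $\alpha=1$. Then $\lambda<1$, and Lemma \ref{lem:apriori} applies to $\delta_{q_*}$ at $a=\xi'(q_*)$, where $\ell=1$. It gives $a>1$ and $h/a<\eps$. We have
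\[
\alpha(q)=\xi''(q)\,J,\qquad J=\frac{e^{-h^2/(2a)}}{\sqrt{2\pi a}}\int\sech^4(x)\,e^{hx/a-x^2/(2a)}dx,\qquad a=\xi'(q).
\]
Let $[\,\cdot\,]$ be the average with respect to the last integrand. Then $(h/a)[x]\le K\eps\le\frac12$, provided that $\eps$ was chosen small enough. On the one hand, at fixed $\eta$ and $q$,
\[
\beta\,\partial_\beta\log\alpha(q)=1-\frac ha[x]+\frac{[x^2]}a>0 .
\]
On the other hand, at fixed $h$,
\[
2a\,\partial_a\log J=\frac{h^2}a-1-\frac{2h}a[x]+\frac{[x^2]}a\ge\eta^2-2>0,
\]
so that $\partial_q\alpha(q)>0$. Hence $d\alpha/d\beta>0$ along the ray wherever $\alpha=1$. The claim follows from \eqref{eq:ends}, part (i) and the implicit function theorem.
\end{proof}

\section{The weak field argument}\label{sec:weak}

We state the main step for an abstract profile, so that it can be used again at zero temperature.

\begin{proposition}\label{prop:marginal}
Let $(B,m)$ be a profile, $p\ge3$, $h\ge0$, $0<a<T$, and $q=(a/T)^{1/(p-1)}$. Suppose that, with all functions evaluated at $Y_a=h+W_a$,
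\begin{equation}\label{eq:marginal}
\E B^2=q,\qquad \E C^2=\frac q{(p-1)a},\qquad \E[C_x^2-2mC^3]\le-\frac{\E C^2}{2a}.
\end{equation}
Then $h^2/T\ge L(p)-K$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Take $K_0$ larger than the constant in Proposition \ref{prop:marginal}. For the pure model $\theta(t)=(t/T)^{1/(p-1)}$, so
\begin{equation}\label{eq:puretheta}
\theta'=\frac\theta{(p-1)t},\qquad \theta''\le-\frac{\theta'}{2t}.
\end{equation}
Let $q$ be the smallest point of the support and let $a=\xi'(q)$. We claim that $R(a)<1$. If $a=0$, this holds because $\xi''(0)=0$. Otherwise, suppose that $R(a)=1$. Then $\Gamma-\theta$ and its derivative vanish at $a$. Since $a<T$ minimizes $G$, we must have $\Gamma_2(a)\le\theta''(a)$. As $X_a=Y_a$, this gives \eqref{eq:marginal}, and Proposition \ref{prop:marginal} contradicts \eqref{eq:weak}.

By the claim, $r\mapsto\Gamma(\xi'(r))-r$ is strictly decreasing near $q$. It vanishes on the support, so $q$ is isolated.

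Now fix a ray with $\eta>0$. The set $RS$ is closed, by continuity of $\cP$ in $(\mu,\beta,h)$. By \eqref{eq:ends}, there is a largest $\beta_1$ at which the ray is in $RS$. The Parisi measure $\delta_q$ at $\beta_1$ has $\alpha(q)<1$ by the claim, and so $F'(q)<1$ by \eqref{eq:Fprime}. By the implicit function theorem, a fixed point with $\alpha(q)<1$ persists for $\beta$ slightly larger than $\beta_1$. These points lie in $AT\setminus RS$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:marginal}]
The hypotheses and the conclusion are unchanged if we normalize the profile and replace $(a,T,h)$ by $(a/\ell^2,T/\ell^2,h/\ell)$. So assume that $C(0)=1$. Let $\rho$ be the density of $Y_a$. In this proof, $\av\cdot$, $\Var$ and $\Cov$ refer to the log-concave probability density
\[
w=\frac{C^2\rho}{\E C^2}=w(0)\,C^2e^{\lambda x-x^2/(2a)},\qquad\text{where now }\lambda=\frac ha .
\]
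Integration by parts gives
\begin{equation}\label{eq:ibp}
\av{g_x}=\av{g\,(4z+x/a-\lambda)}.
\end{equation}
We use this for $g=1,x,z,z^3$. Lemma \ref{lem:profile} shows that all the integrands are bounded by a polynomial times $\rho$. The last hypothesis in \eqref{eq:marginal} reads
\begin{equation}\label{eq:second}
2\av{z^2}+\frac1{4a}\le\av k .
\end{equation}
Since $k\le C\le1$, it follows that $a\ge\frac14$ and $\av{z^2}\le\frac12$.

\emph{Step 1: the weight $w$ lives on the unit scale.}
By \eqref{eq:ibp} and the bound $y\le1+z^2/2$,
\[
\sup w\le\int|w_x|\le\av{(4z+x/a-\lambda)^2}^{1/2}=\av{4y+1/a}^{1/2}\le3 .
\]
So $w$ has mass at least $\frac12$ outside $[-\frac1{12},\frac1{12}]$, which implies $\av{z^2}\ge c$.

By \eqref{eq:second} and Lemma \ref{lem:profile}(c), $\av C\ge2y_0(1-\av C)$, and thus $\av C\ge c$. As $C$ decays exponentially, there is an $x_0$ with $|x_0|\le K$ and $w(x_0)\ge c$. Since $w$ is unimodal with total mass one, it is at most $w(x_0)/e$ at the two points $x_0\pm e/w(x_0)$. Log-concavity then gives
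\begin{equation}\label{eq:tail}
w(x)\le Ke^{-c|x|}.
\end{equation}
In particular $\lambda=4\av z+\av x/a\le K$. Taking $g=z^3$ in \eqref{eq:ibp}, and using $xz^3\ge0$, we find
\[
4\av{z^4}\le3\av{z^2y}+\lambda\av{z^3}\le3\av{z^2}+\tfrac32\av{z^4}+K\av{z^4}^{3/4}.
\]
Hence $\av{z^4}\le K$.

\emph{Step 2: the tilt is smaller than the decay rate of $C$.}
The choices $g=1,x,z$ in \eqref{eq:ibp} give
\[
1=4\Cov(x,z)+\frac{\Var(x)}a,\qquad \av y=4\Var(z)+\frac{\Cov(x,z)}a .
\]
So $\av k\le\av y\le4\Var(z)+1/(4a)$. Comparing with \eqref{eq:second}, we obtain $\av{z^2}\le2\Var(z)$, that is, $2\av z^2\le\av{z^2}$. Put $\Theta=\av{k+z^2}$. By \eqref{eq:second} again, $\Theta\ge3\av{z^2}\ge c$. Therefore
\begin{equation}\label{eq:tilt}
|4\av z|\le\sqrt{8\Theta/3}\le1.7\sqrt\Theta .
\end{equation}

The function $k+z^2$ is nondecreasing in $|x|$. By \eqref{eq:tail}, the bound on $\av{z^4}$ and the decay of $k$, for every $M>0$,
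\[
\Theta\le k(M)+z(M)^2+\av{(1+z^2)\mathbf 1_{|x|>M}}\le z(M)^2+Ke^{-cM}.
\]
We can thus choose an absolute constant $M\ge|\av x|$ with $z(M)\ge0.9\sqrt\Theta$. For $x\ge M$, \eqref{eq:tilt} gives
\[
\Big(\log\frac wC\Big)_x=-2z+4\av z-\frac{x-\av x}a\le-0.1\sqrt\Theta\le-c .
\]
In the same way this derivative is at least $c$ for $x\le-M$. On $[-M,M]$ we have $w/C\le3e^{\lambda M}\le K$. We conclude that $\av{1/C}\le K$.

\emph{Step 3: the self-consistency equations.}
By Lemma \ref{lem:profile}(d), Step 2 and \eqref{eq:marginal},
\[
1-q\le2\,\E C=2\av{1/C}\,\E C^2\le\frac{Kq}{(p-1)a}.
\]
Hence $\log(T/a)=(p-1)\log(1/q)\le(p-1)(1-q)/q\le K/a$. With $\zeta=h/\sqrt a$, this implies
\begin{equation}\label{eq:zeta}
\zeta^2-\frac{h^2}T\le\frac{h^2}a\log\frac Ta\le K\lambda^2\le K .
\end{equation}
Next, $\rho(0)=w(0)\,\E C^2\le3/((p-1)a)$, which means that $\sqrt a\,e^{-\zeta^2/2}\le K/p$. Since $\sqrt a\ge\frac12$ and $\zeta=\lambda\sqrt a\le K\sqrt a$, we get $(1+\zeta)e^{-\zeta^2/2}\le K/p$, or
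\[
\zeta^2\ge2\log p+2\log(1+\zeta)-K .
\]
This first shows that $(1+\zeta)^2\ge c\log p$, and then that $\zeta^2\ge L(p)-K$. Together with \eqref{eq:zeta}, it completes the proof.
\end{proof}

\begin{remark}\label{rem:width}
Take the pure model with $p$ large, $\eta^2=L(p)-K_0$, and $\beta$ large. The bound \eqref{eq:near1} uses only $0<h\le T$, so the support lies within $K/(p\log p)$ of $1$. It is disconnected, by \eqref{eq:ends} and Theorem \ref{thm:weak}. Thus Theorem \ref{thm:window} is false when $c_0$ is a large constant.
\end{remark}

\section{Zero temperature}\label{sec:zero}

Fix a ray $h=\beta b$. In \eqref{eq:P} and \eqref{eq:PDE}, replace $\xi$, $h$ and $\log\cosh x$ by $\xi_0$, $b$ and $|x|$. Replace $\mu[0,\cdot]$ by a nonnegative, nondecreasing, right continuous and integrable function $\gamma$ on $[0,1)$. We use the following known facts.

The minimum of the resulting functional is the ground state energy \cite{ACground}. The minimizer $\gamma_*$ is unique (\cite[Theorem 4]{CHL}, \cite[Theorem 1]{Sellke}) and is not identically zero \cite{ACZ}. If $\mu_\beta$ is the Parisi measure at $(\beta,\beta b)$, then $\beta\mu_\beta[0,q]\to\gamma_*(q)$ at continuity points, along a sequence $\beta\to\infty$. This is shown in the proof of \cite[Theorem 1]{ACground}; see also \cite{ACZ}.

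Define $T,\theta,u,X,\Gamma$ for this problem as in Sect.\ \ref{sec:opt}, with $m=\gamma_*\circ\theta$, and let $a=\inf\{t:m(t)>0\}<T$. The \emph{no overlap gap} property of \cite{Sellke} states that $\Gamma=\theta$ on $[a,T)$. It holds whenever $m$ is strictly increasing on $[a,T)$ \cite[Sect.\ 1.1]{Sellke}.

\begin{proof}[Proof of Corollary \ref{cor:zero}]
Assume \eqref{eq:strong}. For large $\beta$, Theorem \ref{thm:strong}(ii) applies. As $\beta\to\infty$ we have $q_+\to1$, while $q_-$ stays away from $1$. Pass to a subsequence along which $q_-\to q_0<1$. By \eqref{eq:density}, $\beta f\ge c\,\xi_0''(1)^{-1/2}$ on $[q_-,q_+]$. So the limit $\gamma_*$ vanishes on $[0,q_0)$ and is strictly increasing on $[q_0,1)$.

For the converse, let $u_n$ solve the Parisi PDE on $[0,T]$ with coefficient $\min(m,n)$ and terminal value $n^{-1}\log\cosh(nx)$. Then $u_n\to u$ uniformly, since the terminal values converge uniformly and the coefficients converge in $L^1$. On compact subintervals of $[0,T)$ the coefficients are bounded uniformly in $n$, and $|\partial_xu_n|\le1$. The usual interior estimates from Duhamel's formula thus bound each spatial derivative of $u_n$ uniformly in $n$ on such intervals. Hence these derivatives converge uniformly there, and \eqref{eq:ito} remains valid for $u$.

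The function $nu_n(t/n^2,x/n)$ is a positive temperature solution, so Lemma \ref{lem:backward} applies to it. In the limit, $B(t,\pm\infty)=\pm1$. Also $C>0$ for $t<T$: the nonnegative function $C$ solves $\cL C=-mC^2$, so $C(t,x)$ is at least the expectation of $C(s,X_s)$ given $X_t=x$, for $t<s<T$. Thus \eqref{eq:profile} passes to the limit, and $(B(a,\cdot),m(a))$ is a profile.

Suppose that the model is pure and that $\Gamma=\theta$ on $[a,T)$. Then $a>0$, because $\Gamma'$ is bounded near $0$ and $\theta'$ is not. Differentiating twice from the right at $a$, and using \eqref{eq:puretheta} and $X_a=Y_a$, we obtain \eqref{eq:marginal}. By Proposition \ref{prop:marginal}, this is incompatible with \eqref{eq:weak}.
\end{proof}

\section{Appendix}\label{sec:app}

In this section, bounds that are not written explicitly may depend on $\xi$ and $\mu$.

\subsection{Proof of Lemma \ref{lem:backward}}\label{app:backward}
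It suffices to treat finitely supported $\mu$. Indeed, by convergence of the spatial derivatives, the general statement then holds at continuity points of $m$. It extends to all $t<T$ by right continuity, and at $t=T$ we have $B=\tanh$, $m=1$ and $j=0$.

We first check that $B(t,+\infty)=1$, that $C$ is comparable to $e^{-2|x|}$, and that all spatial derivatives of $C$ are $O(e^{-2|x|})$. This is true at time $T$. Suppose that it holds at time $s$, and that $m$ is constant on $[t,s)$. Then
\[
u(t,x)=\frac1m\log\E\exp\big(m\,u(s,x+W_{s-t})\big),
\]
with the usual interpretation for $m=0$. Let $\tilde\E$ be the corresponding tilted expectation. Its density lies between constant multiples of $e^{-|W_{s-t}|}$ and $e^{|W_{s-t}|}$. We have $B(t,x)=\tilde\E B(s,x+W_{s-t})$. Each higher derivative of $u(t,\cdot)$ is a linear combination of joint cumulants, under $\tilde\E$, of $B-1,C,C_x,\dots$ at $(s,x+W_{s-t})$. These functions are bounded and are $O(e^{-2x})$, so the upper bounds follow for $x\ge0$, and by symmetry for all $x$. The lower bound follows from $C(t,x)\ge\tilde\E C(s,x+W_{s-t})$. By induction the claim holds on $[0,T]$. In particular, $z$ and all its spatial derivatives are bounded.

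Put $A=zj-j_x$, $E=2zj+j_x$ and $\cM=\cL-2z\partial_x$. On an interval where $m$ is constant, $\cL\log C=-k-2z^2$. Differentiating this three times in $x$ gives
\[
\cM z=-2zk,\qquad \cM j=(k+2j)j,\qquad \cM j_x=(2k+6j)j_x-2zkj .
\]
Since $\cM(zj)=z\cM j+j\cM z+yj_x$, it follows that
\[
\cM A=(k+5j)A-3zj^2,\qquad \cM E=(4k+8j)E-12zyj .
\]
All coefficients and solutions here are bounded. By the Feynman--Kac formula, the inequality $j\ge0$ propagates backward in time. It implies $y\ge0$, and hence $z\ge0$ on $[0,\infty)$. The last terms in the equations for $A$ and $E$ are then nonpositive on this half-line, and $A=E=0$ at $x=0$. So $A\ge0$ and $E\ge0$ also propagate backward on $[0,\infty)$.

When an atom of mass $\kappa$ is crossed backward in time, $m$ decreases by $\kappa$. Then $j$ increases by $\kappa C$, $A$ increases by $3\kappa zC$, and $E$ does not change. Starting from $j=0$ at time $T$, we obtain \eqref{eq:profile} at all times. \qed

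\subsection{Proof of Lemma \ref{lem:forward}}\label{app:forward}
Let $r=\rho^he^{-mu}$, so that $v^h=-r_x/r$. Where $m$ is constant, $e^{mu}$ solves the backward heat equation, and the Fokker--Planck equation becomes $r_t=\frac12r_{xx}$. At a time $t_i>0$ where $m$ jumps by $\kappa_i$, the function $r$ is multiplied by $e^{-\kappa_iu(t_i,\cdot)}$. Up to a constant factor, therefore,
\[
r(t,x)=t^{-1/2}e^{-(x-h)^2/(2t)}\;\E\exp\Big(-\sum_{0<t_i\le t}\kappa_i\,u\big(t_i,\,h+\tfrac{t_i}t(x-h)+W_{t_i}-\tfrac{t_i}tW_t\big)\Big).
\]
It follows that $|v^h-(x-h)/t|\le m(t)$. The spatial derivatives of this difference are combinations of cumulants of bounded variables, so they are bounded. By symmetry, $v$ is odd.

Before the first $t_i$ we have $v^h=(x-h)/t$, and the lemma is clear. At $t_i$, both $v$ and $v^h$ increase by $\kappa_iB$. This preserves the assertions, since $C>0$, and $C_x\le0$ on $[0,\infty)$.

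Between jumps, let $\cN^h=\partial_t-\frac12\partial_{xx}+v^h\partial_x$. Then $\cN^hv^h=0$. Consequently,
\begin{gather*}
\big(\cN^0+v_x+1/t\big)(v_x-1/t)=0,\qquad \big(\cN^0+3v_x\big)v_{xx}=0,\\
\big(\cN^h+v_x\big)\Big(\frac ht\pm(v-v^h)\Big)=\frac ht\Big(v_x-\frac1t\Big).
\end{gather*}
Away from $t=0$ the drifts are Lipschitz, and the solutions and zeroth order coefficients are bounded. So the Feynman--Kac formula applies. The first equation preserves $v_x\ge1/t$, which gives $v\ge0$ on $[0,\infty)$. The second preserves $v_{xx}\le0$ on $[0,\infty)$, as $v_{xx}(t,0)=0$. The third then has a nonnegative right side, and preserves $|v-v^h|\le h/t$. \qed

\end{document}
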